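\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[lined,boxed,ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Span}{\mathsf{span}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\env}{\mathsf{env}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Matroid Intersection with Almost $n\sqrt{r}$ Independence Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

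\begin{document}
\maketitle

\begin{abstract}
We study the number of independence queries needed to find a largest common independent set of two matroids on $n$ elements. Writing $r$ for the size of this set, we give a randomized \emph{exact} algorithm that makes $\tO(n\sqrt r)+r\,n^{1/2+o(1)}$ queries in expectation. This is at most $n^{1+o(1)}\sqrt r$ for every $r$, and it is $\tO(n\sqrt r)$ whenever $r\le n^{1-\Omega(1)}$. The best previous bound was $\tO(nr^{3/4})$, due to Blikstad. Up to the subpolynomial factor, our bound matches the one that Chakrabarty, Lee, Sidford, Singla, and Wong obtained with the stronger rank oracle.
\smallskip

The algorithm has two parts. The first computes a $(1-\eps)$-\emph{approximate} solution with $n^{1+o(1)}/\eps$ independence queries. Earlier algorithms with almost linear dependence on $n$ had at least quadratic dependence on $1/\eps$. The second finds one augmenting path with $\tO(n)$ independence queries, improving on $\tO(n\sqrt r)$.
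\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A matroid $\M=(V,\I)$ consists of a finite ground set $V$ and a nonempty family $\I$ of \emph{independent} subsets. The family is closed under taking subsets, and any independent set can be enlarged by some element of any larger independent set. The \emph{matroid intersection} problem asks for a largest set that is independent in each of two matroids $\M_1=(V,\I_1)$ and $\M_2=(V,\I_2)$. Bipartite matching and spanning tree packing are special cases. We write $n=|V|$, and $r$ for the size of an optimal solution.

The matroids are given by \emph{independence oracles}, which report whether a queried set is independent. Cunningham~\cite{Cun86} solved the problem with $O(nr^{3/2})$ such queries. Chakrabarty, Lee, Sidford, Singla, and Wong~\cite{CLSSW19} reduced this to $O(nr\log r)$, and Nguyen~\cite{Ngu19} independently obtained $\tO(nr)$. Blikstad, van den Brand, Mukhopadhyay, and Nanongkai~\cite{BBMN21} gave the first subquadratic bound. Blikstad~\cite{Bli21} then gave a randomized algorithm with $\tO(nr^{3/4})$ queries, which has remained the best known (see~\cite[Table~1]{EN26}).

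With a \emph{rank oracle}, which returns the size of a largest independent subset of the queried set, $O(n\sqrt r\log n)$ queries suffice~\cite{CLSSW19}. \emph{Can the same bound be reached with independence queries alone?} Our main result shows that it can, up to a subpolynomial factor. Throughout, $\tO(\cdot)$ hides powers of $\log n$, and $\kappa$ stands for a quantity of the form
\[
\kappa=2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}.
\]

\begin{thm}\label{thm:exact}
There is a randomized algorithm that always returns a largest common independent set and makes $\tO(n\sqrt r)+\kappa\,r\sqrt n$ independence queries in expectation.
\end{thm}

The bound is $\tO(n\sqrt r)$ when $r\le n^{1-c}$ for a constant $c>0$. For $r=\Theta(n)$ it lowers the exponent from $7/4$ to $3/2+o(1)$.

Like its predecessors, the algorithm computes an approximate solution and then augments it. We improve both steps. For approximation, the best bounds with nearly linear dependence on $n$ were $O(n\log r/\eps^2)$, by Huang and Kobayashi~\cite{HK26}, and $\tO(n/\eps+r/\eps^5)$, by Blikstad and Tu~\cite{BT25}.

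\begin{thm}\label{thm:apx}
There is a randomized algorithm that makes $\tO(n/\eps)+\kappa\sqrt{nr}/\eps$ independence queries and returns a common independent set whose size is at least $(1-\eps)r$ with probability at least $1-1/n$.
\end{thm}

For a single augmentation, the best bound was $\tO(n\sqrt r)$~\cite{BBMN21}. Blikstad and Tu~\cite{BT25} identified this step as the obstacle to a faster exact algorithm. We bring its cost down to nearly linear.

\begin{thm}\label{thm:aug}
Given $S\in\I_1\cap\I_2$, one can find a common independent set of size $|S|+1$, or correctly report that none exists, with $O(n\log^6n)$ independence queries in expectation.
\end{thm}

These bounds count queries. The remaining work is a polynomial number of arithmetic operations and random samples. We do not know whether the factor $\kappa$ can be removed when $r$ is close to $n$. We also do not settle whether $\tO(n)$ queries suffice for the exact problem, which is open even with a rank oracle.

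\subsection{Our Techniques}

\paragraph{Ordered sweeps.}
An augmenting path is a path in the exchange graph of the current solution $S$. Binary search finds a neighbor of an element outside $S$ with $O(\log n)$ queries, but there is no such primitive for elements of $S$. A breadth first search may therefore spend $n$ queries on every layer. However, if the vertices are ordered, then one sweep of $\tO(n)$ queries follows \emph{all} paths that respect the order.

We give forward arcs length $0$ and backward arcs length $1$. Balls of polylogarithmic radius are then cheap, so we can compute a directed low-diameter decomposition. This gives a new order in which forward arcs stay forward and each backward arc survives with probability at most $1/2$. After $O(\log n)$ rounds, one sweep decides reachability.

\paragraph{Smoothing a matroid.}
The dual of matroid intersection minimizes $h_1(y)+h_2(w-y)$, where $h_i(y)$ is the largest $y$-weight of an independent set of $\M_i$. Accelerated gradient descent on a smoothed dual would converge at rate $1/\eps$. Adding random noise to $y$ smooths $h_i$, but one run of the greedy algorithm then gives only a noisy gradient, and the variance cancels the gain from acceleration.

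We construct a smooth approximation of $h_i$ whose gradient can be computed to inverse polynomial accuracy with $n^{1+o(1)}$ queries. We average $K$ randomly shifted copies of the matroid, take a Moreau envelope, and recurse on each copy at a scale $K$ times smaller. After a random shift, only about a $1/K$ fraction of the elements can enter or leave the greedy solution at the smaller scale. All other elements can be contracted or deleted. So the $K$ copies together are about as large as their parent.

\paragraph{From a dual solution to an integral one.}
We do not round a fractional solution directly. We perturb the weights $w$ at random and minimize the dual over boxes of geometrically decreasing size. This gives an integer vector $y$ that is nearly stationary for the unsmoothed dual. The level sets of $y$ and $w-y$ split the two matroids into direct sums, and the optimum hardly changes. Since $w$ is random, there must be almost $n$ summands in total. Two exact reduction rules then remove a constant fraction of the elements, and we repeat.

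\subsection{Related Works}

The first polynomial algorithm for matroid intersection is due to Edmonds~\cite{Edm70}. Besides the approximation bounds above, Blikstad~\cite{Bli21} obtained $\tO(n\sqrt r/\eps)$ independence queries and Quanrud~\cite{Qua24} obtained $\tO(n/\eps+r^{3/2}/\eps^3)$. With a rank oracle, $O(n\log n/\eps)$ queries suffice~\cite{CLSSW19}, and Theorem~\ref{thm:apx} almost matches this. First-order methods were applied to the problem in~\cite{CLSSW19}, where Frank--Wolfe iterations produce a fractional solution. For the weighted problem, which we do not treat, see Ene and Nguyen~\cite{EN26} and Terao~\cite{Ter26}.

Several of our tools come from elsewhere. The decomposition in Section~\ref{sec:aug} uses the light and heavy vertices of Bernstein, Nanongkai, and Wulff-Nilsen~\cite{BNW22}, the search over prefixes of~\cite{Sch08,ABC24}, and the random order argument of~\cite{CKR04}. Haeupler, Jiang, and Saranurak~\cite{HJS25} use such decompositions to bootstrap shortcut constructions. In Section~\ref{sec:smooth}, contracting and deleting the elements whose status cannot change is as in Eppstein's offline spanning tree algorithm~\cite{Epp94}. The inner loop there is the stochastic dual coordinate ascent of Shalev-Shwartz and Zhang~\cite{SZ13}, analyzed in the manner of~\cite{Sha16}. Randomized smoothing for accelerated methods appears in~\cite{DBW12}.

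Section~\ref{sec:apx} uses Frank's weight splitting~\cite{Fra81}, Nesterov's acceleration~\cite{Nes83} in the form of~\cite{AT06}, and the Karp--Sipser rules~\cite{KS81}. Its shrinking boxes are analogous to recursive regularization~\cite{All18}. Its two union bounds are in the spirit of Quanrud's sparsification~\cite{Qua24} and of the isolation lemma~\cite{MVV87}.

\section{Preliminaries}

\subsection{Notation}

\noindent\textbf{Sets and vectors.} We write $I+e$ and $I-e$ for adding and removing an element, $\one_I$ for the indicator vector of $I$, and $y(I)=\sum_{e\in I}y_e$. The norm $\|\cdot\|$ is Euclidean. The \emph{box} $B(y,R)$ is $\{y':\|y'-y\|_\infty\le R\}$, and its points are \emph{within $R$} of $y$. Vectors are restricted to smaller ground sets, or padded with zeros, as needed. We assume that $n$ exceeds a large absolute constant and that $r\ge1$.
\smallskip

\noindent\textbf{Matroids.} We write $|\N|$ for the number of elements of a matroid $\N$. Restriction, deletion and contraction are written $\N|A$, $\N\setminus A$ and $\N/A$. The polytope $P(\N)$ is the convex hull of the indicator vectors of independent sets. We let $h_\N(y)$ be the largest value of $y(I)$ over independent sets $I$, and call the maximizers \emph{$y$-optimal}. The size of a largest common independent set of $\N_1$ and $\N_2$ is $\opt(\N_1,\N_2)$.
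\smallskip

\noindent\textbf{Exchange graph.} For $S\in\I_1\cap\I_2$, the graph $G(S)$ has vertex set $V\cup\{s,t\}$. For $a\in S$ and $b\notin S$, it has the arc $(s,b)$ if $S+b\in\I_1$, the arc $(b,t)$ if $S+b\in\I_2$, the arc $(a,b)$ if $S-a+b\in\I_1$, and the arc $(b,a)$ if $S-a+b\in\I_2$.
\smallskip

\noindent\textbf{Queries.} Every query we make asks whether $I+e$ is independent, for a set $I$ already known to be independent. Such a query to a minor or truncation of $\N$ costs at most one such query to $\N$, once a basis of the contracted set is known. A query to a direct sum costs one query to the summand containing $e$, as also observed in~\cite{EN26}. So a query to any matroid built in this paper costs at most one query to $\M_1$ or $\M_2$.

\subsection{Matroid Theory and Convexity}

The next two facts are classical; see \cite[Chapters 40 and 41]{Sch03}.

\begin{fact}[Matroid intersection]\label{fact:mi}
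A set $S\in\I_1\cap\I_2$ has maximum size if and only if $G(S)$ has no $s$--$t$ path. Suppose that $s=u_0,u_1,\dots,u_q=t$ is a path and that there is no arc $(u_i,u_j)$ with $j>i+1$. Then $S\triangle\{u_1,\dots,u_{q-1}\}$ is a common independent set of size $|S|+1$. Moreover, $P(\M_1)\cap P(\M_2)$ is the convex hull of the common independent sets.
\end{fact}

\begin{fact}[Optimal sets]\label{fact:opt}
An independent set $I$ is $y$-optimal if and only if, for all $e\in I$ and $f\notin I$, we have $y_e\ge0$, we have $y_f\le0$ when $I+f$ is independent, and we have $y_f\le y_e$ when $I-e+f$ is independent. In that case $\{e\in I:y_e\ge\theta\}$ spans $\{e:y_e\ge\theta\}$ for every $\theta>0$. The greedy algorithm finds such a set with one query per element.
\end{fact}

\begin{fact}[Binary search \cite{CLSSW19,Ngu19}]\label{fact:search}
Let $I$ be independent, let $b\notin I$, and let $A\subseteq I$ be ordered. With $O(\log n)$ queries one can find the first $a\in A$ such that $I-a+b$ is independent, or report that there is none.
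\end{fact}

A convex function is \emph{$\beta$-smooth} if its gradient is $\beta$-Lipschitz. For a convex function $f:\R^E\to\R$ and $\sigma>0$, the \emph{Moreau envelope} is $\env_\sigma f(y)=\min_u\{f(u)+\|u-y\|^2/(2\sigma)\}$.

\begin{fact}[See \cite{BC17}]\label{fact:env}
The function $\env_\sigma f$ is convex and $(1/\sigma)$-smooth. Its gradient at $y$ is the unique $p$ with $p\in\partial f(y-\sigma p)$. If $f$ is $L$-Lipschitz, then $f-\sigma L^2/2\le\env_\sigma f\le f$. Every $\beta$-smooth convex function $g$ satisfies $\ip{\nabla g(x)-\nabla g(y)}{x-y}\ge\|\nabla g(x)-\nabla g(y)\|^2/\beta$.
\end{fact}

\section{Exchange Graph Exploration via Ordered Sweeps}\label{sec:aug}

In this section we prove Theorem~\ref{thm:aug}. We find all arcs at $s$ and $t$ with $2n$ queries. Every other arc has exactly one endpoint $b\notin S$. By Fact~\ref{fact:search}, we can search for an in-neighbor or an out-neighbor of $b$ in any subset of $S$ with $O(\log n)$ queries. We \emph{record} every arc found in this way.

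An \emph{ordered clustering} is an ordered partition of $V$ into \emph{clusters}, such that any two elements of a cluster can reach each other along recorded arcs. These paths may leave the cluster. An arc between different clusters is \emph{forward} if it goes to a later cluster, and \emph{backward} otherwise. We contract each cluster to a vertex, and give forward arcs length $0$ and backward arcs length $1$.

Let $U$ be a set of clusters containing $n_U$ elements in total, and let $X\subseteq U$. The ball $\Out_U(X,\ell)$ consists of the clusters at distance at most $\ell$ from $X$ in the subgraph induced by $U$. The ball $\In_U(X,\ell)$ is defined in the same way with distances to $X$.

\subsection{Finding Balls}

\begin{lem}[Finding Balls]\label{lem:ball}
The ball $\Out_U(X,\ell)$ can be computed with $O((\ell+1)n_U\log n)$ queries, and afterwards each of its clusters is reachable from $X$ along recorded arcs. The symmetric statement holds for $\In_U(X,\ell)$.
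\end{lem}

\begin{proof}
We first show how to close a set of marked clusters under forward arcs. Scan the clusters $C\in U$ in order. If $C$ is unmarked, search for an in-neighbor of each $b\in C\setminus S$ in the earlier marked clusters, and mark $C$ if one is found. Then, if $C$ is marked, search repeatedly for an out-neighbor of each $b\in C\setminus S$ in the later unmarked clusters of $U$, marking each cluster found.

Consider a forward arc leaving a marked cluster. The first kind of search marks its head if the head is outside $S$, and the second kind does so if the tail is outside $S$. Each $b$ has at most two failed searches, and each successful search marks a cluster. So the sweep costs $O(n_U\log n)$ queries.

Starting from $X$, one sweep gives the ball of radius $0$. Given the ball $Y$ of some radius, the same two kinds of search, with no restriction on the order, mark all clusters of $U$ that receive an arc from $Y$. One more sweep then gives the ball of the next radius.
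\end{proof}

\subsection{Removing Backward Arcs}

Let $D=\lceil C\log^2n\rceil$ for a large constant $C$. Algorithm~\ref{alg:dec} returns an ordered partition of $U$ into \emph{groups}. All of its recursive calls use the lengths defined by the old order.

\begin{algorithm}[ht]
\caption{\texttt{Decompose}$(U)$}\label{alg:dec}
\DontPrintSemicolon
\lIf{$|U|\le1$}{\Return $U$ as a group (or nothing, if $U$ is empty)}
Sample $\lceil C\log n\rceil$ clusters of $U$ independently and uniformly, and compute the in-ball and out-ball of radius $D$ of each\;
Call $x\in U$ \emph{out-light} if at most $60\%$ of the samples lie in $\Out_U(\{x\},D)$. Otherwise call it \emph{in-light} if at most $60\%$ lie in $\In_U(\{x\},D)$, and \emph{heavy} if not\;
Let $X$ be the largest of the three classes, in uniformly random order $x_1,x_2,\dots$\;
Choose $\ell,\ell'\in\{1,\dots,D\}$ independently and uniformly\;
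\uIf{$X$ is the heavy class}{
$Y\leftarrow\Out_U(X,\ell)$ and $Y'\leftarrow\In_Y(X,\ell')$\;
\Return \texttt{Decompose}$(U\setminus Y)$, the group $Y'$, \texttt{Decompose}$(Y\setminus Y')$\;}
\uElseIf{$X$ is the out-light class}{
Binary search for the least $j$ such that $Y=\Out_U(\{x_1,\dots,x_j\},\ell)$ has $|Y|\ge|U|/10$, and abort if $|Y|>0.9|U|$\;
\Return \texttt{Decompose}$(U\setminus Y)$, \texttt{Decompose}$(Y)$\;}
\Else{Do the same with in-balls, and \Return \texttt{Decompose}$(Y)$, \texttt{Decompose}$(U\setminus Y)$\;}
\end{algorithm}

\begin{lem}[Halving]\label{lem:halve}
Run on the set of all clusters, \texttt{Decompose} makes $O(n\log^5n)$ queries and aborts with probability at most $n^{-2}$. If it does not abort, merging each group gives a new ordered clustering. An arc that was not backward is not backward in the new clustering. An arc that was backward is backward in the new clustering with probability at most $1/2$.
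\end{lem}

\begin{proof}
The balls of the samples determine the three classes. By Hoeffding's inequality, with probability at least $1-n^{-2}$, in every call each out-light cluster $x$ has $|\Out_U(\{x\},D)|\le0.7|U|$, and likewise for in-light clusters. The index $j$ exists because $|X|\ge|U|/3$. Its minimality then gives $|Y|<0.8|U|$, so there is no abort.

Each recursive call has at most $0.9|U|$ clusters, so the depth is $O(\log n)$. A call computes $O(\log n)$ balls of radius at most $D$. The query bound follows from Lemma~\ref{lem:ball}.

If $x$ and $x'$ are heavy, then some sample is reachable from $x$ and reaches $x'$ along recorded arcs. Every cluster of $Y'$ is reachable from $X$ and reaches $X$. So merging $Y'$ gives a valid cluster.

An arc $(a,b)$ is backward in the new clustering only if the call that separates its endpoints has $a$ inside an out-ball and $b$ outside it, or $b$ inside an in-ball and $a$ outside it. This is impossible for an arc of length $0$. For an arc of length $1$, the endpoint inside the ball must be at distance exactly equal to the radius.

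In the heavy case this has probability at most $2/D$. In the out-light case, $\ell$ must equal one of the prefix minima of the sequence of distances from $x_1,x_2,\dots$ to $a$. A randomly ordered sequence has at most $1+\ln n$ distinct prefix minima in expectation, and $\ell$ is independent of the order. So the probability is at most $(1+\ln n)/D$. The in-light case is symmetric. Summing over the $O(\log n)$ levels gives at most $1/2$.
\end{proof}

\subsection{Finding One Augmenting Path}

\begin{proof}[Proof of Theorem~\ref{thm:aug}]
Start with singleton clusters in any order, and apply Lemma~\ref{lem:halve} $\lceil4\log_2n\rceil$ times. There are at most $n^2$ arcs. So with probability at least $1/2$, no run aborts and no backward arc remains.

Let $U$ be the set of all clusters, and let $X$ consist of those containing an out-neighbor of $s$. Compute $\Out_U(X,0)$ and $\Out_U(X,1)$. If they differ, or if a run aborted, start again. Otherwise this ball contains exactly the elements reachable from $s$, and all of them are reachable along recorded arcs. The expected cost is $O(n\log^6n)$. If $t$ is not reachable, then $S$ is maximum by Fact~\ref{fact:mi}.

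Otherwise we know a simple $s$--$t$ path. For each vertex on it other than $s$, we find its earliest in-neighbor on the path. For $t$ and for the out-neighbors of $s$, this is already known. For any other vertex outside $S$, it takes one binary search. For the vertices in $S$, scan the path vertices $b\notin S$ in order, and repeatedly extract those out-neighbors of $b$ on the path that have not yet been found. The total cost is $O(n\log n)$ queries.

Following these pointers back from $t$ gives a path with no arc that skips a vertex. Fact~\ref{fact:mi} now gives the larger set.
\end{proof}

\section{Smoothing a Matroid via Recursive Perturbation}\label{sec:smooth}

This section concerns a single matroid. Its goal is the following theorem.

\begin{thm}[Smoothing]\label{thm:smooth}
Fix a constant $c\ge1$. Let $\M$ be a matroid of rank at most $k$ on a set $E$ of at most $n$ elements, and let $n^{-c}\le\rho\le n^c$. One can sample a convex function $\Phi:\R^E\to\R$ that has the following properties with probability at least $1-n^{-2}$.
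\begin{enumerate}
\item[(a)] $|\Phi(y)-h_\M(y)|\le k\rho$ for all $y$.
\item[(b)] $\Phi$ is $O(\rho^{-1}\log n)$-smooth, and $\nabla\Phi(y)\in P(\M)$ for all $y$.
\item[(c)] Let $\|y\|_\infty\le n^c$. Let $A\subseteq E$ contain every $y'$-optimal set for every $y'$ within $\rho$ of $y$. Then $\nabla\Phi(y)$ is supported on $A$. Given $y$ and $A$, a randomized procedure makes at most $\kappa|A|$ queries in expectation and returns a vector $g$ with $\E\|g-\nabla\Phi(y)\|^2\le n^{-c}$.
\end{enumerate}
\end{thm}

Property (c) holds for all $y$ and $A$ at once, so they may depend on $\Phi$.

\subsection{Freezing Elements}

Let $I$ be a $y$-optimal set of a matroid $\N$. The \emph{threshold} of an element $f$ is
\[
\theta_f=\sup\big(\{0\}\cup\{\theta>0: f\in\Span\{e\in I:y_e\ge\theta\}\}\big).
\]
Thus $\theta_f=y_f$ if $f\in I$, $\theta_f=0$ if $f\notin\Span(I)$, and $\theta_f=\infty$ if $f$ is a loop. In the remaining case, $\theta_f$ is the least weight of an element of $I$ in the circuit of $I+f$. The thresholds depend only on $I$ and the weights on $I$, and they satisfy $\theta\ge y$. By Fact~\ref{fact:search}, they can be computed with $O(|\N|\log n)$ queries. For $e\in I$ we also define
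\[
\underline\theta_e=\max\big(\{0\}\cup\{y_f:f\notin I,\ I-e+f\text{ is independent}\}\big).
\]

For $\eta>0$, call $e\in I$ \emph{frozen in} if $y_e>\underline\theta_e+2\eta$. Call $f\notin I$ \emph{frozen out} if $y_f<\theta_f-2\eta$. Let $\N[y,\eta]$ be the minor obtained by contracting the elements frozen in and deleting those frozen out.

\begin{lem}[Freezing]\label{lem:freeze}
If $y'$ is within $\eta$ of $y$, then every $y'$-optimal set contains the elements frozen in and avoids the elements frozen out. The frozen elements can be found with $O(|\N|\log n)$ queries.
\end{lem}

\begin{proof}
Let $J$ be $y'$-optimal, and let $f$ be frozen out. If $f$ is a loop then $f\notin J$. If $\theta_f=0$ then $y'_f<0$, so again $f\notin J$. Otherwise $f$ is the unique $y'$-lightest element of a circuit. If $f$ were in $J$, some other element $g$ of this circuit would lie outside $\Span(J-f)$, and $J-f+g$ would be heavier than $J$.

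Now let $e$ be frozen in, and suppose that $e\notin J$. Since $y'_e>0$, the set $J+e$ contains a circuit, all of whose elements $g$ have $y'_g\ge y'_e$. Some $g\ne e$ in this circuit lies outside $\Span(I-e)$. Then $g\notin I$ and $I-e+g$ is independent. Hence $y_g\le\underline\theta_e<y_e-2\eta$, which contradicts $y'_g\ge y'_e$.

The thresholds identify the elements frozen out. To find those frozen in, start with the candidates $e\in I$ that have $y_e>2\eta$. For each $f\notin I$, repeatedly search for a candidate $e$ with $y_e\le y_f+2\eta$ such that $I-e+f$ is independent, and discard it. There are $O(|\N|)$ searches in total.
\end{proof}

The \emph{logistic distribution of scale $\sigma$} is the symmetric distribution with distribution function $1/(1+\exp(-x/\sigma))$. The logarithm of this function is $(1/\sigma)$-Lipschitz. So if $z$ has this distribution and we condition on $z\le x$, then $z\ge x-2\eta$ with probability at most $2\eta/\sigma$.

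\begin{lem}[Few Elements Remain]\label{lem:few}
Fix $\N$ and $u$, and let $z$ have independent logistic entries of scale $\sigma$. Then $\E\exp\big(|\N[u+z,\eta]|\big)\le\exp(13|\N|\eta/\sigma)$.
\end{lem}

\begin{proof}
Let $y=u+z$. Almost surely the $y$-optimal set $I$ is unique. Let $X_0$ and $X_1$ count the unfrozen elements outside $I$ and inside $I$.

Condition on $I$ and on the weights in $I$. By Fact~\ref{fact:opt}, the weights $y_f$ for $f\notin I$ are then independent, and each is conditioned only on $y_f\le\theta_f$. So each such $f$ is unfrozen independently with probability at most $2\eta/\sigma$. Hence
\[
\E\exp(2X_0)\le\big(1+(\exp(2)-1)\cdot2\eta/\sigma\big)^{|\N|}\le\exp(13|\N|\eta/\sigma).
\]
Next condition on $I$ and on the weights outside $I$. The weights $y_e$ for $e\in I$ are then independent, and each is conditioned only on $y_e\ge\underline\theta_e$. This gives the same bound for $X_1$. The Cauchy--Schwarz inequality completes the proof.
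\end{proof}

\subsection{The Smooth Function}

Let $K=\lceil2^{\sqrt{\log n\log\log n}}\rceil$, and let $d$ be the least integer with $(2/K)^d\le n^{-c-2}$. Then $K^d=n^{O(1)}$, and $(\log n)^{O(d)}$ is of the form $\kappa$. Let $Z=\Theta(\log n)$ be sufficiently large, and define
\[
\rho_i=\rho/K^i,\qquad \sigma_i=\rho_i/(2Z+2).
\]

Take a complete $K$-ary tree of depth $d$. Each node $j$ at depth $i+1$ receives a vector $z_j\in\R^E$ of independent logistic entries of scale $\sigma_i$. With probability at least $1-n^{-3}$, every such entry has absolute value at most $Z\sigma_i$. In that case we say that the noise is \emph{bounded}.

For a minor $\N$ of $\M$ and a node $v$ at depth $i$, define
\[
\Phi_v^\N=
\begin{cases}
\env_{\sigma_d}h_\N&\text{if }i=d,\\[2pt]
\env_{\sigma_i}\Big(u\mapsto\frac1K\sum_j\Phi_j^\N(u+z_j)\Big)&\text{if }i<d,
\end{cases}
\]
where $j$ ranges over the children of $v$. The function in Theorem~\ref{thm:smooth} is $\Phi=\Phi^\M_{\rm root}$.

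Write $G_v^\N=\nabla\Phi_v^\N$. By Fact~\ref{fact:env}, at a leaf $G_v^\N(y)$ is the unique $p$ that is a convex combination of $(y-\sigma_dp)$-optimal sets. At an internal node it is the unique $p$ with
\begin{equation}\label{eq:fix}
p=\frac1K\sum_jG_j^\N(y-\sigma_ip+z_j).
\end{equation}
By induction, $G_v^\N(y)\in P(\N)\subseteq[0,1]^E$.

\begin{lem}[Locality]\label{lem:local}
Suppose that the noise is bounded, and let $v$ have depth $i$.
\begin{enumerate}
\item[(a)] $|\Phi_v^\N-h_\N|\le k\rho_i$.
\item[(b)] Suppose that for every $y'$ within $\rho_i$ of $y$, every $y'$-optimal set of $\N$ contains $X$ and avoids $Y$. Let $\N'=(\N/X)\setminus Y$. Then $G_v^\N(y)=\one_X+G_v^{\N'}(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction from the leaves and the inequality $(Z+1)\sigma_i+\rho_{i+1}\le\rho_i$.

For (a), note that all the functions involved have subgradients in $P(\N)$. So they are $k$-Lipschitz in $\ell_\infty$ and $\sqrt k$-Lipschitz in $\ell_2$. At depth $i$, the shifts add at most $kZ\sigma_i$ to the error, and the envelope adds at most $k\sigma_i/2$.

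For (b), let $p=\one_X+G_v^{\N'}(y)$. If $y'$ is within $\rho_i$ of $y$, then the $y'$-optimal sets of $\N$ are exactly the sets $X\cup J$ where $J$ is $y'$-optimal in $\N'$. At a leaf, take $y'=y-\sigma_dp$. Then $p$ is a convex combination of $y'$-optimal sets of $\N$, so $p=G_v^\N(y)$.

At an internal node, each point $y-\sigma_ip+z_j$ is within $(Z+1)\sigma_i$ of $y$. So the induction hypothesis applies to the child $j$ at that point. It turns equation~\eqref{eq:fix} for $\N'$ into equation~\eqref{eq:fix} for $\N$ and $p$. Again $p=G_v^\N(y)$ by uniqueness.
\end{proof}

\subsection{Evaluating the Gradient}

Algorithm~\ref{alg:grad} solves~\eqref{eq:fix} by updating one child at a time. Let $T=\lceil2Kd\ln K\rceil=O(K\log n)$.

\begin{algorithm}[ht]
\caption{\texttt{Gradient}$(v,\N,y)$, for a node $v$ at depth $i$}\label{alg:grad}
\DontPrintSemicolon
\lIf{$v$ is a leaf or $|\N|=0$}{\Return $0$}
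Set $p_j\leftarrow0$ for each child $j$ of $v$. Throughout, $\bar p$ denotes $\frac1K\sum_jp_j$\;
\For{$T$ iterations}{
$u\leftarrow y-\sigma_i\bar p$, and let $\hat u$ be $u$ rounded to multiples of $\sigma_{i+1}$\;
Choose a child $j$ uniformly at random\;
Compute $\N'=\N[\hat u+z_j,2\rho_{i+1}]$, and let $X$ be the set of elements frozen in\;
$q\leftarrow\one_X+\texttt{Gradient}(j,\N',u+z_j)$\;
$p_j\leftarrow(p_j+q)/2$\;}
\Return $\bar p$\;
\end{algorithm}

All the vectors $p_j$ stay in $[0,1]^E$. Suppose that the noise is bounded and that the input at the root has $\|y\|_\infty\le n^c$. Then every entry of every $\hat u$ lies in a fixed set $\Gamma$ of size $n^{O(1)}$, namely the multiples of $\sigma_d$ in $[-3n^c,3n^c]$. We only consider such calls.

The points $\hat u$ depend on the noise, so we analyze the worst possible choice at every node. Define $W_v(\N)=|\N|$ at a leaf. At an internal node of depth $i$, define
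\[
W_v(\N)=|\N|+\max_{\hat u}\sum_jW_j\big(\N[\hat u+z_j,2\rho_{i+1}]\big),
\]
where $\hat u$ ranges over the vectors on the ground set of $\N$ with entries in $\Gamma$.

\begin{lem}[Total Size]\label{lem:size}
With probability at least $1-n^{-3}$, we have $W_{\rm root}(\M|A)\le(\log n)^{O(d)}|A|$ for all $A\subseteq E$.
\end{lem}

\begin{proof}
Let $H=1+\ln|\Gamma|+52(Z+1)=O(\log n)$ and $\lambda_i=H^{i-d}$. We claim that for every fixed minor $\N$ and every node $v$ at depth $i$,
\begin{equation}\label{eq:mgf}
\E\exp(\lambda_iW_v(\N))\le\exp(|\N|).
\end{equation}
This is clear at a leaf.

At an internal node, fix $\hat u$ and let $\N_j=\N[\hat u+z_j,2\rho_{i+1}]$. The minor $\N_j$ depends only on $z_j$, and the function $W_j(\cdot)$ depends only on the noise strictly below $j$. Different children are independent. Since $2\rho_{i+1}/\sigma_i=4(Z+1)/K$, the induction hypothesis and Lemma~\ref{lem:few} give
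\[
\E\exp\Big(\lambda_{i+1}\sum_jW_j(\N_j)\Big)\le\prod_j\E\exp(|\N_j|)\le\exp\big(52(Z+1)|\N|\big).
\]
Bounding the maximum over the $|\Gamma|^{|\N|}$ choices of $\hat u$ by a sum, we get $\E\exp(\lambda_{i+1}W_v(\N))\le\exp(H|\N|)$. Jensen's inequality now gives~\eqref{eq:mgf}.

By Markov's inequality, $\lambda_0W_{\rm root}(\M|A)$ exceeds $(1+5\ln n)|A|$ with probability at most $n^{-5|A|}$. A union bound over the nonempty sets $A$ completes the proof.
\end{proof}

\begin{lem}[Computing the Gradient]\label{lem:grad}
Fix bounded noise, and let $v$ have depth $i$. The output $g$ of \texttt{Gradient}$(v,\N,y)$ satisfies
\[
\E\|g-G_v^\N(y)\|^2\le(2/K)^{d-i}\,W_v(\N).
\]
The expected number of queries is $O(T\log n)\cdot(T/K)^{d-i}\,W_v(\N)$.
\end{lem}

\begin{proof}
At a leaf the squared error is at most $|\N|$, and there are no queries. Now let $v$ be internal, and write $W'=W_v(\N)-|\N|$. In each iteration, conditioned on the past, the random child satisfies $\E\,W_j(\N')\le W'/K$. Each of the $T$ iterations makes $O(|\N|\log n)$ queries and one recursive call. The query bound follows by induction.

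For the error, let $p^*=G_v^\N(y)$, $u^*=y-\sigma_ip^*$ and $p_j^*=G_j^\N(u^*+z_j)$. Put $a_j=p_j-p_j^*$ and $\bar a=\frac1K\sum_ja_j$. By~\eqref{eq:fix}, we have $\bar a=\bar p-p^*$ and $u-u^*=-\sigma_i\bar a$. We track the potential
\[
\Psi=\frac1K\sum_j\|a_j\|^2+K\|\bar a\|^2,
\]
which is initially at most $2K|\N|$.

Consider one iteration. Every point within $\rho_{i+1}$ of $u+z_j$ is within $2\rho_{i+1}$ of $\hat u+z_j$. So Lemmas~\ref{lem:freeze} and~\ref{lem:local}(b) give $q=G_j^\N(u+z_j)+\xi$, where $\xi$ is the error of the recursive call. By induction,
\[
\E\|\xi\|^2\le\mu:=(2/K)^{d-i-1}W'/K.
\]
Let $b_0=G_j^\N(u+z_j)-p_j^*$ and $b=b_0+\xi$. Since $\Phi_j^\N$ is $(K/\sigma_i)$-smooth, Fact~\ref{fact:env} gives $\ip{\bar a}{b_0}\le-\|b_0\|^2/K$.

The update replaces $a_j$ by $(a_j+b)/2$ and $\bar a$ by $\bar a+(b-a_j)/(2K)$. When we expand the squares, the two multiples of $\|b-a_j\|^2$ cancel. So $\Psi$ changes by exactly
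\[
\frac{\|b\|^2-\|a_j\|^2}{2K}+\ip{\bar a}{b}-\ip{\bar a}{a_j}.
\]
The terms involving $b$ satisfy
\[
\frac{\|b\|^2}{2K}+\ip{\bar a}{b}\le\frac{\|b_0\|^2+\|\xi\|^2}{K}+\ip{\bar a}{b_0}+\frac{\|\bar a\|^2+\|\xi\|^2}{2}\le\frac{\|\bar a\|^2}{2}+\|\xi\|^2.
\]
Averaging over $j$, the expected change in $\Psi$ is at most $-\Psi/(2K)+\mu$. After $T$ iterations, $\E\Psi\le2K|\N|K^{-d}+2K\mu$. Therefore
\[
\E\|\bar a\|^2\le2K^{-d}|\N|+2\mu\le(2/K)^{d-i}(|\N|+W').\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Assume that the noise is bounded and that the event of Lemma~\ref{lem:size} holds. Part (a) is Lemma~\ref{lem:local}(a). Part (b) holds because $1/\sigma_0=O(\rho^{-1}\log n)$. For (c), Lemma~\ref{lem:local}(b) gives $\nabla\Phi(y)=G^{\M|A}_{\rm root}(y)$, so we call \texttt{Gradient} on $\M|A$. Since $W_{\rm root}(\M|A)\le\kappa|A|\le n^2$ and $T/K=O(\log n)$, Lemma~\ref{lem:grad} gives the stated error and cost.
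\end{proof}

\section{Approximation Algorithm using Independence Oracle}\label{sec:apx}

In this section we prove Theorem~\ref{thm:apx}. A maximal common independent set $S_0$ can be found with $O(n)$ queries, and it satisfies $|S_0|\ge r/2$. Let $k=\min\{n,2|S_0|\}$, so that $r\le k\le2r$, and truncate both matroids to rank at most $k$. This does not change the problem.

The algorithm works in rounds. At the start of a round it has two matroids $\N_1,\N_2$ of rank at most $k$ on a set $E$ of $m\le n$ elements. The values $n$ and $k$ stay fixed throughout, as does an accuracy parameter $\delta\in[n^{-2},1]$. Let
\[
\nu=n^{210},\qquad\Lambda=\lceil5\nu\ln n/\delta\rceil.
\]
In each round we draw independent integer weights $w_e\ge\Lambda$ with $\Pr[w_e\ge\Lambda+j]=(1-1/\nu)^j$ for $j=0,1,2,\dots$. With probability at least $1-n^{-4}$, all of them are at most $(1+\delta)\Lambda$, and we assume this below. The dual objective is
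\[
F(y)=h_{\N_1}(y)+h_{\N_2}(w-y).
\]
It is convex and $2k$-Lipschitz in $\ell_\infty$. It is at least $w(S)$ for every common independent set $S$. Moving $y_e$ to the nearest point of $[0,w_e]$ does not increase it, so $B(0,2\Lambda)$ contains a global minimizer.

\subsection{Minimizing over a Box}

For a point $y$, let $\theta^1$ be the thresholds of $\N_1$ at $y$, and let $\theta^2$ be those of $\N_2$ at $w-y$. Then $\theta^1+\theta^2\ge w$. We first show that this inequality is nearly tight for only a few elements.

\begin{lem}[Few Tight Elements]\label{lem:tight}
With probability at least $1-n^{-2}$ over $w$, for every $y\in B(0,4\Lambda)$ only $O(k\log n)$ elements satisfy $\theta^1_e+\theta^2_e\le w_e+\nu/2$.
\end{lem}

\begin{proof}
Let $\chi_e=\lceil\theta_e^1\rceil+\lceil\theta_e^2\rceil$. The vector $\chi$ is determined by two independent sets and by their weights rounded up, which are integers in $[0,6\Lambda]$. So $\chi$ belongs to a family of $n^{O(k)}$ vectors that does not depend on $w$. We have $w\le\chi$, and each element counted by the lemma has $w_e>\chi_e-\nu$.

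Fix a vector $\chi$ in the family, and condition on the set of elements with $w_e>\chi_e-\nu$. Each of them independently has $w_e>\chi_e$ with probability at least $(1-1/\nu)^\nu\ge1/4$. So the probability that there are at least $j$ of them and yet $w\le\chi$ is at most $(3/4)^j$. A union bound with a suitable $j=O(k\log n)$ proves the lemma.
\end{proof}

We assume this event from now on. Let $1\le R\le2\Lambda$ and $B(y^0,R)\subseteq B(0,4\Lambda)$. To minimize $F$ over this box, set
\[
\rho=\delta R/\log^2n.
\]
Then $5\rho\le R$ and $10\rho\le\nu/2$. Apply Theorem~\ref{thm:smooth} with $c=300$ to $\N_1$ and $\N_2$, obtaining $\Phi_1$ and $\Phi_2$. Let $\Phi(y)=\Phi_1(y)+\Phi_2(w-y)$. This function is within $2k\rho$ of $F$, and it is $\beta$-smooth for some known $\beta=O(\rho^{-1}\log n)$.

Let $A_0$ be the union of a $y^0$-optimal set of $\N_1$ and a $(w-y^0)$-optimal set of $\N_2$. We work in the slightly smaller box
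\[
Q=\{y\in B(y^0,R):|y_e-y^0_e|\le R-5\rho\text{ for all }e\in A_0\}.
\]

\begin{lem}[Cleaning]\label{lem:clean}
Given $x\in Q$, with $O(n\log n)$ queries we can find $x'\in Q$ and a set $A$ of size $O(k\log n)$ such that $\Phi(x')\le\Phi(x)$ and the following holds. For every $y'$ within $2\rho$ of $x'$, the set $A$ contains every $y'$-optimal set of $\N_1$ and every $(w-y')$-optimal set of $\N_2$.
\end{lem}

\begin{proof}
Compute an $x$-optimal set $I_1$ of $\N_1$, a $(w-x)$-optimal set $I_2$ of $\N_2$, and the thresholds. Let
\[
A=A_0\cup I_1\cup I_2\cup\{e:\theta^1_e+\theta^2_e\le w_e+10\rho\}.
\]
Lemma~\ref{lem:tight} bounds its size. Let $x'=x$ on $A$. For $e\notin A$, choose
\[
x'_e\in[\,w_e-\theta^2_e+5\rho,\ \theta^1_e-5\rho\,]\cap[\,y^0_e-R,\ y^0_e+R\,].
\]

We check that this is possible. The first interval is nonempty because $e\notin A$. We claim that $\theta^1_e\ge y^0_e-R+5\rho$, which is clear unless the right side is positive. In that case $e$ is spanned in $\N_1$ by the elements of $A_0$ with $y^0$-weight at least $y^0_e$. Their $x$-weights are at least $y^0_e-R+5\rho$, so the claim follows from Fact~\ref{fact:opt}. Symmetrically, $\theta^2_e\ge w_e-y^0_e-R+5\rho$. Hence the two intervals meet.

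At $x'$ the sets $I_1$ and $I_2$ are still optimal, and the thresholds are unchanged. So each $e\notin A$ is frozen out of both matroids for $\eta=2\rho$. Lemma~\ref{lem:freeze} gives the stated property of $A$. By Theorem~\ref{thm:smooth}(c), $\nabla\Phi(x')$ is supported on $A$, where $x$ and $x'$ agree. Convexity then gives $\Phi(x)\ge\Phi(x')$.
\end{proof}

Algorithm~\ref{alg:box} is an accelerated gradient method. Its iterates move slowly, so it only needs to clean them occasionally. Its parameters are
\[
\tau=\frac{\rho}{2R}\sqrt{\frac kn},\qquad L=\Big\lceil\frac{4\ln n}{\tau}\Big\rceil,\qquad\alpha_t=\frac{(1-\tau)^{L-t}}{\beta\tau^2}.
\]

\begin{algorithm}[ht]
\caption{\texttt{BoxMin}$(y^0,R)$}\label{alg:box}
\DontPrintSemicolon
$x_0\leftarrow y^0$ and $z_0\leftarrow y^0$\;
\For{$t=0,1,\dots,L-1$}{
\lIf{$t$ is a multiple of $\lfloor\sqrt{n/k}\rfloor$}{replace $x_t$ and $A$ using Lemma~\ref{lem:clean}}
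$u_t\leftarrow(1-\tau)x_t+\tau z_t$\;
Compute an estimate $g_t$ of $\nabla\Phi(u_t)$ by Theorem~\ref{thm:smooth}(c), using $A$\;
$z_{t+1}\leftarrow$ the point of $Q$ closest to $z_t-\tau\alpha_{t+1}g_t$\;
$x_{t+1}\leftarrow(1-\tau)x_t+\tau z_{t+1}$\;}
\Return $x_L$\;
\end{algorithm}

\begin{lem}[Box Minimization]\label{lem:box}
With probability $1-O(n^{-2})$, \texttt{BoxMin} returns $y\in B(y^0,R)$ with
\[
F(y)\le\min_{B(y^0,R)}F+\delta kR.
\]
Given that $\Phi_1$ and $\Phi_2$ satisfy Theorem~\ref{thm:smooth}, its expected number of queries is $\tO(n/\delta)+\kappa\sqrt{nk}/\delta$.
\end{lem}

\begin{proof}
All iterates lie in $Q$. Both $u_t$ and $x_{t+1}$ are within $2R\tau=\rho\sqrt{k/n}$ of $x_t$. So $u_t$ is within $\rho$ of the most recently cleaned point, and $A$ satisfies the hypothesis of Theorem~\ref{thm:smooth}(c) for both matroids.

There are $\tO(1/\delta)$ cleaning steps, each costing $\tO(n)$ queries. There are $L=\tO(\sqrt{n/k}/\delta)$ gradient computations, each costing $O(\kappa k\log n)$ queries in expectation. This gives the query bound. By Markov's inequality, with probability at least $1-n^{-2}$ we have $\|g_t-\nabla\Phi(u_t)\|\le n^{-4}$ for all $t$.

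Choose $y^*\in Q$ within $5\rho$ of a minimizer of $F$ over $B(y^0,R)$. We have $x_{t+1}-u_t=\tau(z_{t+1}-z_t)$. So smoothness and convexity give
\[
\Phi(x_{t+1})\le(1-\tau)\Phi(x_t)+\tau\Phi(y^*)+\tau\ip{\nabla\Phi(u_t)}{z_{t+1}-y^*}+\frac{\beta\tau^2}{2}\|z_{t+1}-z_t\|^2.
\]
The projection step gives
\[
2\tau\alpha_{t+1}\ip{g_t}{z_{t+1}-y^*}\le\|z_t-y^*\|^2-\|z_{t+1}-y^*\|^2-\|z_{t+1}-z_t\|^2.
\]
Multiply the first inequality by $\alpha_{t+1}$, and use $\alpha_t=(1-\tau)\alpha_{t+1}$ and $\beta\tau^2\alpha_{t+1}\le1$. It follows that
\[
\alpha_t\big(\Phi(x_t)-\Phi(y^*)\big)+\tfrac12\|z_t-y^*\|^2
\]
increases by at most $\tau\alpha_{t+1}\cdot n^{-4}\cdot2R\sqrt n$ in step $t$. Cleaning does not increase it.

We have $\sum_t\tau\alpha_{t+1}\le\alpha_L$ and $\Phi(y^0)-\Phi(y^*)\le nR$. Summing over $t$ and dividing by $\alpha_L$, we obtain
\[
\Phi(x_L)-\Phi(y^*)\le(1-\tau)^LnR+\tfrac12\beta\tau^2nR^2+2Rn^{-7/2}=O(k\rho\log n).
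\]
Passing from $\Phi$ to $F$, and from $y^*$ to the minimizer, adds $O(k\rho)$. The total is at most $\delta kR$ by the choice of $\rho$.
\end{proof}

\subsection{Splitting into Blocks}

\begin{lem}[A Nearly Stationary Point]\label{lem:stat}
With $O(\log n)$ calls to \texttt{BoxMin} and $O(n)$ further queries, we can find an integer vector $y\in B(0,5\Lambda)$ with the following property. If all the calls succeed, then $F(y')\ge F(y)-\Delta$ for all $y'\in B(y,1)$, where $\Delta=O(\delta k\log n)$.
\end{lem}

\begin{proof}
Let $R_j=2\Lambda/2^j$, and let $J$ be the last index with $R_J\ge2$. Put $y^{(-1)}=0$ and $y^{(j)}=\texttt{BoxMin}(y^{(j-1)},R_j)$ for $0\le j\le J$. All these boxes lie in $B(0,4\Lambda)$. We claim that
\begin{equation}\label{eq:slope}
F(y^{(j)})-\min_{B(y^{(j)},R_j)}F\le(j+1)\delta kR_j.
\end{equation}
For $j=0$ this holds because the first box contains a global minimizer.

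For $j\ge1$, let $F_1$ and $F_2$ be the minima of $F$ over $B(y^{(j-1)},R_j)$ and $B(y^{(j-1)},2R_j)$. Convexity and the induction hypothesis give
\[
F_1-F_2\le\tfrac12\big(F(y^{(j-1)})-F_2\big)\le j\delta kR_j.
\]
We have $F(y^{(j)})\le F_1+\delta kR_j$ and $B(y^{(j)},R_j)\subseteq B(y^{(j-1)},2R_j)$. This proves~\eqref{eq:slope}.

It remains to round $x=y^{(J)}$. Compute an $x$-optimal set $I_1$ of $\N_1$ and a $(w-x)$-optimal set $I_2$ of $\N_2$. For $\zeta\in[0,1)$, let $y_e=\lfloor x_e+\zeta\rfloor$, so that $w_e-y_e=\lceil w_e-x_e-\zeta\rceil$. Both roundings are nondecreasing maps that fix $0$. By Fact~\ref{fact:opt}, the sets $I_1$ and $I_2$ remain optimal, so $F(y)=y(I_1)+(w-y)(I_2)$.

For uniformly random $\zeta$, this expression has mean $F(x)$. So we can choose $\zeta$ with $F(y)\le F(x)$ without further queries. Since $B(y,1)\subseteq B(x,R_J)$ and $R_J<4$, the lemma follows from~\eqref{eq:slope}.
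\end{proof}

For a matroid $\N$ and a vector $y$, let $\N^y$ be the direct sum of the minors
\[
\big(\N|\{e:y_e\ge\theta\}\big)\big/\{e:y_e>\theta\},
\]
where $\theta$ ranges over the distinct entries of $y$. We call these summands \emph{blocks}. One greedy pass gives bases of all the contracted sets. Every independent set of $\N^y$ is independent in $\N$. By Fact~\ref{fact:opt}, every $y$-optimal set of $\N$ is independent in $\N^y$.

Let $y$ be the vector from Lemma~\ref{lem:stat}, and put $\N_1'=\N_1^y$ and $\N_2'=\N_2^{w-y}$.

\begin{lem}[Small Loss]\label{lem:loss}
$\opt(\N_1',\N_2')\ge\opt(\N_1,\N_2)-O(\delta k\log n)$.
\end{lem}

\begin{proof}
Let $P_1$ be the convex hull of the $y$-optimal sets of $\N_1$, and let $P_2$ be that of the $(w-y)$-optimal sets of $\N_2$. Suppose that $\|u\|_\infty\le1/3$. Since $y$ is integral, Fact~\ref{fact:opt} shows that every $(y+u)$-optimal set is $y$-optimal. The same holds for $w-y$. Therefore
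\[
F(y+u)-F(y)=\max_{p_1\in P_1,\,p_2\in P_2}\ip{p_1-p_2}{u}.
\]
The left side is at least $-\Delta$ for every such $u$. By the minimax theorem, there are $p_1\in P_1$ and $p_2\in P_2$ with $\|p_1-p_2\|_1\le3\Delta$.

Their coordinatewise minimum $x$ lies in $P(\N_1')\cap P(\N_2')$. The entries of $y$ and $w-y$ have absolute value at most $7\Lambda$, so
\[
\Lambda\cdot\opt(\N_1,\N_2)\le F(y)=\ip{y}{p_1}+\ip{w-y}{p_2}\le\ip wx+21\Lambda\Delta\le(1+\delta)\Lambda\|x\|_1+21\Lambda\Delta.
\]
Since $\|x\|_1\le k$, we get $\|x\|_1\ge\opt(\N_1,\N_2)-\delta k-21\Delta$. Fact~\ref{fact:mi} gives $\opt(\N_1',\N_2')\ge\|x\|_1$.
\end{proof}

Let $\gamma=1/30$.

\begin{lem}[Many Blocks]\label{lem:blocks}
With probability at least $1-n^{-2}$ over $w$, the following holds. Whenever $w=y^1+y^2$ for integer vectors $y^1,y^2\in B(0,7\Lambda)$, the number of distinct entries of $y^1$ plus the number of distinct entries of $y^2$ exceeds $(1-\gamma)m$.
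\end{lem}

\begin{proof}
A pair $(y^1,y^2)$ that violates the bound is described by a list of $\lfloor(1-\gamma)m\rfloor$ integers, together with an index into this list for each of its $2m$ entries. Since $14\Lambda+1\le\nu n^3$, there are at most $(\nu n^3)^{(1-\gamma)m}n^{2m}$ such pairs. Any given vector equals $w$ with probability at most $\nu^{-m}$. So the failure probability is at most $(n^5\nu^{-\gamma})^m=n^{-2m}$.
\end{proof}

\subsection{Shrinking the Instance}

\begin{lem}[Shrinking]\label{lem:shrink}
Suppose that $\N_1'$ and $\N_2'$ have more than $(1-\gamma)m$ blocks in total. With $O(m)$ queries we can construct an integer $a\ge0$ and matroids $\N_1'',\N_2''$ of rank at most $k$ on at most $(1-\gamma)m$ elements, such that
\[
\opt(\N_1'',\N_2'')\ge\opt(\N_1',\N_2')-a.
\]
Any common independent set $S$ of the new matroids can be converted, without queries, into one of size $|S|+a$ for $\N_1'$ and $\N_2'$.
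\end{lem}

\begin{proof}
A block with two elements is either a \emph{pair} of parallel non-loop elements or a direct sum of two one-element matroids. We split every block of the second kind, which only increases the number of blocks.

\emph{Case 1: one of the matroids, say $\N_1'$, has at least $\gamma m$ one-element blocks.} Let $X$ be the set of their elements. Each of them is a loop or a coloop of $\N_1'$. Let $J$ be a maximal $\N_2'$-independent set of these coloops. Put
\[
\N_1''=\N_1'\setminus X,\qquad\N_2''=(\N_2'/J)\setminus(X\setminus J),\qquad a=|J|.
\]
A new solution $S$ converts to $S\cup J$.

Conversely, let $S'$ be an old solution. In $\N_2'$, the set $J$ spans $S'\cap X$. Extend $J$ by a set $S\subseteq S'\setminus X$ to a maximal $\N_2'$-independent subset of $J\cup(S'\setminus X)$. Then $J\cup S$ spans $S'$. So $S$ is a new solution of size at least $|S'|-|J|$.

\emph{Case 2: there are fewer than $2\gamma m$ one-element blocks in total.} The sum of $|C|-2$ over all blocks $C$ is less than $2\gamma m$. So the same sum over the blocks with $|C|\ge3$ is less than $4\gamma m$, and these blocks have total size less than $12\gamma m$. Call an element \emph{plain} if both of its blocks are pairs. Fewer than $14\gamma m$ elements are not plain. Hence more than $(1-28\gamma)m=2\gamma m$ elements lie in pairs of $\N_1'$ whose two elements are both plain.

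We remove these pairs one at a time, and let $a$ be their number. Let $\{e,f\}$ be such a pair. If it is also a pair of the second matroid, we delete it. This lowers the optimum by one, and a solution converts back by adding $e$.

Otherwise the second matroid has pairs $\{e,e'\}$ and $\{f,f'\}$. We delete $e$ and $f$, and make $\{e',f'\}$ a pair of the second matroid. A new solution omits $e'$ or $f'$, so it converts back by adding $e$ or $f$. An old solution containing both $e'$ and $f'$ contains neither $e$ nor $f$, and we can drop $e'$. Any other old solution loses at most one element when $e$ and $f$ are deleted. So the optimum drops by one here too.

The remaining plain elements stay plain, so the process can continue. The ranks never increase.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apx}]
We may assume that $\eps\ge1/(2n)$, since this accuracy already forces an exact solution. Let $\delta=\eps/(C\log^2n)$ for a large constant $C$. In each round we draw $w$, compute $y$ by Lemma~\ref{lem:stat}, form $\N_1'$ and $\N_2'$, and apply Lemma~\ref{lem:shrink}. If there are too few blocks, we stop and return the empty set.

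After $O(\log n)$ rounds the ground set is empty. We convert the empty solution back through all the rounds. The result is always a common independent set of $\M_1$ and $\M_2$.

With probability $1-O(n^{-2}\log^2n)$, the events of Theorem~\ref{thm:smooth} and Lemmas~\ref{lem:tight}, \ref{lem:box} and~\ref{lem:blocks} hold every time they are used. Then Lemma~\ref{lem:loss} bounds the total loss by $O(\delta k\log^2n)\le\eps r$.

There are $O(\log^2n)$ calls to \texttt{BoxMin}. So the expected number of queries made before any of these events fails is $\tO(n/\eps)+\kappa\sqrt{nr}/\eps$. We stop a run, returning the empty set, if it exceeds ten times this bound. By Markov's inequality, a run succeeds with probability at least $1/2$. The best of $\lceil\log_2n\rceil$ independent runs has the stated guarantee.
\end{proof}

\section{Exact Algorithm using Independence Oracle}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
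Compute $k$ with $r\le k\le2r$ as in Section~\ref{sec:apx}, and apply Theorem~\ref{thm:apx} with $\eps=1/(2\sqrt k)$. This makes $\tO(n\sqrt r)+\kappa\,r\sqrt n$ queries and returns a common independent set $S$ with $\E[r-|S|]\le\sqrt r+1$.

Now apply Theorem~\ref{thm:aug} repeatedly until it reports that the current set is maximum. The answer is always correct. The expected number of calls is $O(\sqrt r)$, and each makes $O(n\log^6n)$ queries in expectation.
\end{proof}

\end{document}
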